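\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hilb}{\mathbf{Hilb}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Elementary components in three-space]{Elementary components of prescribed shape in the Hilbert scheme of points of three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

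\begin{document}

\begin{abstract}
Slicing the lexicographic double-generic initial ideal of a component of the Hilbert scheme of points of $\A^3$ gives a partition $\lambda$, whose parts we call \emph{layers}. We prove that a non-trivial elementary component of length $d$ has dimension at most $d+(\sum_j\sqrt{\lambda_j})^2$. Conversely, every shape in which the numbers $\sqrt{\lambda_j}$ are the sides of a polygon is a limit of shapes of elementary components, and these components attain the bound asymptotically. So every real number $\geq 3$ is a limit of ratios dimension/length of elementary components. We deduce that the Hilbert scheme of $d$ points of $\PP^3$ has at least $\exp(c\,d/\log^8 d)$ components, far more than it has Borel-fixed points, and we give a version for every Hilbert polynomial. These results hold in every characteristic. We also disprove a conjecture of Bertone, Cioffi and Roggero on minimal Hilbert functions.
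\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be an algebraically closed field and let $H_d$ be the Hilbert scheme of subschemes of length $d$ of $\A^3_K$. Its components are assembled from the \emph{elementary} ones, which parameterize schemes with a one-point support. In dimension two the only elementary component is that of a reduced point \cite{Fo}. From dimension four on, tangent space computations yield many elementary components \cite{CEVV,J19,SS,GGGL}, and in high dimension a form of Murphy's law holds \cite{J20}.

These computations have not succeeded in dimension three, where the tangent spaces are too large. Iarrobino proved that $\dim H_d$ grows faster than linearly \cite{I72} and that $H_{78}$ is reducible \cite{I84}. Further loci of excess dimension are constructed in \cite{GGGL,Si}. Such a locus shows that a non-smoothable component exists, but by itself it does not tell us the invariants of that component, nor whether two loci lie on different components. We refer to \cite{J24,Si} for the state of the problem.

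Bertone, Cioffi and Roggero \cite{BCR} proposed to tell components apart by means of their \emph{double-generic initial ideals}, and to bound their number in this way. The purpose of this paper is to show that, in dimension three, the sizes of the slices of this ideal can be prescribed almost at will, up to scale and a small error. The mechanism is a dimension bound that is a concave function of these sizes and that certain explicit families nearly attain. A component containing such a family has almost no dimension to lose, and concavity then forces one of its elementary constituents to have nearly the shape of the family.

In Section \ref{sec:layers} we define the partition $\lambda(W)$ of a component $W$ into \emph{layers}. In Section \ref{sec:upper} we prove that
\[
\dim W\leq d+\Big(\sum_j\sqrt{\lambda_j(W)}\Big)^2
\]
for every elementary component of length $d>1$ (Theorem \ref{th:upper}). In Section \ref{sec:lower} we construct the families that approach this bound (Theorem \ref{th:lower}).

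Section \ref{sec:main} contains the main result (Theorem \ref{th:main}). Let $\alpha_1,\dots,\alpha_k$ be the sides of a polygon, scaled so that $\sum\alpha_j^2=1$. Then there are elementary components $W$, of lengths $d\to\infty$, with
\[
\frac{\lambda_j(W)}{d}\longrightarrow\alpha_j^2,\qquad \frac{\dim W}{d}\longrightarrow 1+(\alpha_1+\dots+\alpha_k)^2 .
\]
Thus the elementary components have a continuum of asymptotic types. Triangles already give infinitely many elementary components whose general member lies on a surface of multiplicity at most three (Corollary \ref{cor:ratios}). The components are not described explicitly.

In Section \ref{sec:applications} we turn to applications. There are at least $\exp(c\,m^{1/9})$ elementary components of length at most $m$, and $H_d$ has at least $\exp(c\,d/\log^8d)$ components (Theorem \ref{th:count}). The latter bound holds for every Hilbert scheme of $\PP^n$, $n\geq3$, with $d$ replaced by the last Gotzmann coefficient (Corollary \ref{cor:general}). Since $\Hilb_d(\PP^3)$ has only $\exp(O(d^{2/3}))$ Borel-fixed points, a single one is the double-generic initial ideal of at least $\exp(d^{1-o(1)})$ components (Corollary \ref{cor:borel}). We end with a component that contradicts the conjecture in \cite[\S6.2]{BCR} (Proposition \ref{prop:conj}).

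The number of components was already studied by Iarrobino. His result \cite[Theorem 3]{I73}, which we know only through \cite{Si}, is quoted there as growth ``at least exponential in $d$''. The superlinear growth of $\dim H_d$ gives infinitely many elementary components, hence growth faster than any polynomial. A literal bound $C^d$ with $C>1$ would be stronger than our estimate for the total number. It would, however, require exponentially many elementary components in infinitely many lengths, and we know of no argument that provides them. Theorems \ref{th:upper} and \ref{th:main} are unaffected by this point.

Several ingredients are borrowed. Detecting components by a dimension count is Iarrobino's idea \cite{I72}, and commuting matrices are used for the same purpose in \cite{Gu,Si}. The layers are the colengths of Green's partial elimination ideals \cite{Gr}, and slices of this kind serve to bound tangent spaces in \cite{RS}. Lemma \ref{lem:mink} is an elementary analogue of the Minkowski-type inequalities of \cite{Te,KT}. The count in Lemma \ref{lem:family} follows the one for cells of affine Springer fibres \cite{GKM}.

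\section{Generalities}\label{sec:gen}

The field $K$ has arbitrary characteristic, except in Subsection \ref{sub:conj}. We set $S:=K[x,y,z]$, $R:=K[x,y]$ and $\mm:=(x,y)R$. The colength of an ideal $I$ is $\col I$. If $\Gamma$ is a finite scheme, $\OO_\Gamma$ is its coordinate ring. \emph{Component} always means irreducible component. Every component of $\Hilb_d(\A^n)$ is stable under translations, because these form a connected group.

We will use the following three facts.
\begin{itemize}
\item[(F1)] Consider the quadruples $(X,Y,Z,v)$, where $X,Y,Z$ are commuting $d\times d$ matrices and $v$ generates $K^d$ as a $K[X,Y,Z]$-module. Sending a quadruple to the annihilator of $v$ in $S$ makes them a principal $\GL_d$-bundle over $H_d$ \cite[Proposition 3.7]{JS}.
\item[(F2)] The variety of pairs of commuting nilpotent $d\times d$ matrices is irreducible of dimension $d^2-1$ (\cite{Ba} in characteristic zero, \cite{Pr} in general).
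\item[(F3)] Every finite subscheme of $\A^2$ is a limit of reduced ones \cite{Fo}.
\end{itemize}

A component $W$ of $\Hilb_d(\A^n)$ has \emph{length} $\ell(W):=d$. It is \emph{elementary} if each of its members is supported at a single point. We call $\Hilb_1(\A^n)=\A^n$ the \emph{trivial} elementary component. The next lemma goes back to \cite{I73}; we include the proof.

\begin{lemma}\label{lem:product}
Let $W_1,\dots,W_r$ be elementary components whose lengths add up to $d$. The closure of the set of disjoint unions $\Gamma_1\sqcup\dots\sqcup\Gamma_r$, with $\Gamma_i\in W_i$, is a component of $\Hilb_d(\A^n)$ of dimension $\sum\dim W_i$. Every component arises in this way from a unique multiset $\{W_1,\dots,W_r\}$.
\end{lemma}

\begin{proof}
A finite scheme deforms independently at the points of its support. Hence the union map, defined on the open set of disjoint tuples in $\prod\Hilb_{d_i}(\A^n)$, is \'etale. Any product of components meets this open set, by translation. So the closure of its image is a component of the same dimension.

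Let $W$ be any component. The number of points of the support attains its maximum $r$ on a dense open subset of $W$. Choose $\Gamma_1\sqcup\dots\sqcup\Gamma_r$ in this subset and on no other component, and choose a component $W_i$ through each $\Gamma_i$. The component built from the $W_i$ must be $W$, and the $W_i$ are elementary because $r$ is maximal.

Finally, the unions in which each $\Gamma_i$ lies on no component other than $W_i$ form a dense constructible subset of $W$. Two such subsets meet, and the connected pieces of a common member determine the multiset.
\end{proof}

We call $W_1,\dots,W_r$ the \emph{constituents} of $W$.

\section{The layers of a component}\label{sec:layers}

\begin{definition}
For $\Gamma\in H_d$ and $j\geq0$, let $A_j(\Gamma)$ be the image of $R+Rz+\dots+Rz^{j-1}$ in $\OO_\Gamma$. The \emph{layers} of $\Gamma$ are the non-zero numbers among
\[
\lambda_j(\Gamma):=\dim_K A_j(\Gamma)/A_{j-1}(\Gamma),\qquad j\geq1 .
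\]
\end{definition}

The $R$-module $A_j/A_{j-1}$ is cyclic, say isomorphic to $R/I_j$, and multiplication by $z$ maps it onto $A_{j+1}/A_j$. So $\lambda(\Gamma)=(\lambda_1,\lambda_2,\dots)$ is a partition of $d$. It does not change when $\Gamma$ is translated.

Each function $\dim A_j$ is the rank of a map of vector bundles on $H_d$, so it is lower semicontinuous. Hence $\lambda$ is constant on a dense open subset of a component $W$. We denote this value by $\lambda(W)$. Then
\begin{equation}\label{eq:semi}
\lambda_1(W)+\dots+\lambda_j(W)\geq\dim A_j(\Gamma)\qquad\text{for all }\Gamma\in W\text{ and all }j.
\end{equation}

\begin{remark}\label{rem:gin}
Add a homogenizing variable $x_0$ and use the deglex order with $x_0\prec x\prec y\prec z$. The double-generic initial ideal of the closure of $W$ in $\Hilb_d(\PP^3)$ is the saturated initial ideal of a general member \cite[Sections 2--4]{BCR}. It is therefore generated by the lexicographic initial ideal $J\subset S$ of a general $\Gamma\in W$. The layer $\lambda_j(W)$ is the number of terms $x^ay^bz^{j-1}$ outside $J$.
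\end{remark}

\begin{lemma}\label{lem:additive}
If $W_1,\dots,W_r$ are the constituents of a component $W$ of $H_d$, then $\lambda_j(W)=\sum_i\lambda_j(W_i)$ for every $j$.
\end{lemma}

\begin{proof}
Take general $\Gamma_i\in W_i$ and let $\Gamma$ be their union. Then $\lambda(\Gamma_i)=\lambda(W_i)$ and $\lambda(\Gamma)=\lambda(W)$, and the supports of the $\Gamma_i$ have distinct images in the $(x,y)$-plane. By the Chinese remainder theorem the idempotents of $\OO_\Gamma$ come from $R$. Thus $A_j(\Gamma)=\bigoplus_iA_j(\Gamma_i)$.
\end{proof}

For a finite sequence $\nu$ of non-negative real numbers we write
\[
\|\nu\|:=\Big(\sum_j\sqrt{\nu_j}\Big)^2 .
\]
This function is homogeneous of degree one.

\section{An upper bound for the dimension}\label{sec:upper}

We first estimate the endomorphisms of $\OO_\Gamma$ as an $R$-module.

\begin{lemma}\label{lem:mink}
If $I,J\subseteq R$ are ideals of finite colength, then
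\[
\sqrt{\col IJ}\leq\sqrt{\col I}+\sqrt{\col J}.
\]
\end{lemma}

\begin{proof}
For any term order, $\mathrm{in}(I)\,\mathrm{in}(J)\subseteq\mathrm{in}(IJ)$. So we may assume that $I$ and $J$ are monomial. For real $t\geq0$ let $f_I(t)$ be the least $q$ with $x^{\lfloor t\rfloor}y^q\in I$, so that $\int_0^\infty f_I=\col I$. If $0<\theta<1$, then $\lfloor\theta t\rfloor+\lfloor(1-\theta)t\rfloor\leq\lfloor t\rfloor$, and therefore
\[
f_{IJ}(t)\leq f_I(\theta t)+f_J((1-\theta)t).
\]
Integration gives $\col IJ\leq\theta^{-1}\col I+(1-\theta)^{-1}\col J$. The infimum of the right-hand side over $\theta$ is $(\sqrt{\col I}+\sqrt{\col J})^2$.
\end{proof}

\begin{proposition}\label{prop:end}
For every $\Gamma\in H_d$ we have $\dim_K\End_R(\OO_\Gamma)\leq\|\lambda(\Gamma)\|$.
\end{proposition}

\begin{proof}
Set $e_{ij}:=\dim\Hom_R(R/I_i,R/I_j)$. Since $\Hom$ is left exact in both arguments, the filtration $A_\bullet$ gives $\dim\End_R(\OO_\Gamma)\leq\sum_{i,j}e_{ij}$. The modules are cyclic, so $e_{ij}\leq\lambda_j$ for all $i,j$.

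Let $i<j$, so that $\lambda_i\geq\lambda_j$. Since $(I_i:I_j)I_j\subseteq I_i$, Lemma \ref{lem:mink} gives $\col(I_i:I_j)\geq(\sqrt{\lambda_i}-\sqrt{\lambda_j})^2$. Hence
\[
e_{ji}=\lambda_i-\col(I_i:I_j)\leq2\sqrt{\lambda_i\lambda_j}-\lambda_j .
\]
Thus $e_{ij}+e_{ji}\leq2\sqrt{\lambda_i\lambda_j}$ for $i<j$. Together with $e_{ii}\leq\lambda_i$, this gives the result.
\end{proof}

\begin{theorem}\label{th:upper}
If $W$ is a non-trivial elementary component of $H_d$, then
\[
\dim W\leq d+\|\lambda(W)\|.
\]
\end{theorem}

\begin{proof}
Put $\lambda:=\lambda(W)$. If $\lambda_2=0$, a general member of $W$ lies on a graph $z=g(x,y)$ and is smoothable by (F3). Then $W$ is the component of reduced schemes, which is not elementary because $d>1$. So $\lambda_2>0$.

Let $W_0$ be the set of $\Gamma\in W$ that are supported at the origin and have $\lambda(\Gamma)=\lambda$. Then $\dim W=\dim W_0+3$. For $\Gamma\in W_0$ the $R$-module $\OO_\Gamma$ is not cyclic. Otherwise $\OO_\Gamma/\mm\OO_\Gamma$ would be spanned by $1$, and Nakayama's lemma would give $A_1(\Gamma)=\OO_\Gamma$.

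Let $\mathcal T$ be the set of quadruples $(X,Y,Z,v)$ over $W_0$. It has dimension $\dim W_0+d^2$ by (F1), and its matrices are nilpotent. Project $\mathcal T$ to the pairs $(X,Y)$. Among commuting nilpotent pairs, those admitting a cyclic vector form a non-empty open set, which the image avoids. So the image has dimension at most $d^2-2$, by (F2).

In a fibre, $Z$ is a nilpotent element of the commutant of $X$ and $Y$. This commutant has dimension at most $\|\lambda\|$ by Proposition \ref{prop:end}, and its nilpotent elements form a proper closed subset. The vector $v$ contributes $d$ more parameters. Therefore
\[
\dim W_0+d^2\leq(d^2-2)+(\|\lambda\|-1)+d. \qedhere
\]
\end{proof}

\section{Families that nearly attain the bound}\label{sec:lower}

In this section we fix integers $k\geq2$, $w\geq1$ and $D_1,\dots,D_k$ such that
\begin{equation}\label{eq:gaps}
D_k\geq1,\qquad D_j-D_{j+1}\geq w\quad(1\leq j<k).
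\end{equation}
We set $\sigma:=\sum_jD_j$.

The ring $P:=S/(z^k)$ is a free $R$-module with basis $e_j:=z^{j-1}$, $1\leq j\leq k$. We grade this module by $\deg x=\deg y=1$ and $\deg e_j=-D_j$. Then $P_{\geq0}=\bigoplus_j\mm^{D_j}e_j$. An $R$-submodule $N\subseteq P$ is \emph{admissible} if
\[
P_{\geq w}\subseteq N\subseteq P_{\geq0}.
\]
By \eqref{eq:gaps} we have $zP_{\geq0}\subseteq P_{\geq w}$. So every admissible submodule is an ideal of $P$ and defines a finite subscheme of $\A^3$.

\begin{lemma}\label{lem:family}
There is an irreducible variety $U$ with
\[
\dim U\geq\Big(1-\frac1w\Big)\frac{\sigma^2}2
\]
and there are pairwise distinct admissible submodules $N_u$, $u\in U$, with the following properties. The quotients $P/N_u$ have a common basis of terms, in which the matrices of $x,y,z$ are regular functions of $u$. Their length $d$ satisfies
\begin{equation}\label{eq:length}
\frac12\sum_jD_j^2\leq d\leq\frac12\sum_jD_j^2+3\sigma w .
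\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be the quotient of $P_{\geq0}$ by the $R$-submodule generated by the elements $y^{D_j+1}e_j$. It is a free $K[x]$-module of rank $s:=\sigma+k$, with basis $x^{D_j-i}y^ie_j$ for $0\leq i\leq D_j$ and $1\leq j\leq k$. List this basis as $f_1,\dots,f_s$, by increasing $j$ and then by increasing $i$. Each $yf_b$ is either $xf_{b+1}$ or $0$. So $y$ acts on $B$ as $xT$, where $T$ is a constant matrix with $T_{ab}=0$ unless $a=b+1$. The image of $P_{\geq w}$ in $B$ is $x^wB$.

A random function $\{1,\dots,s\}\to\{1,\dots,w\}$ separates a given pair with probability $1-1/w$. After sorting the values of a suitable function, we obtain integers $w\geq\mu_1\geq\dots\geq\mu_s\geq1$ such that the set $\Pi:=\{(a,b):\mu_a>\mu_b\}$ has
\[
|\Pi|\geq\Big(1-\frac1w\Big)\binom s2\geq\Big(1-\frac1w\Big)\frac{\sigma^2}2 .
\]
Note that $(a,b)\in\Pi$ implies $a<b$.

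Consider the affine space of matrices $u$ over $K[x]$ such that $\deg u_{ab}<\mu_a-\mu_b$ for $(a,b)\in\Pi$, and $u_{ab}=0$ otherwise. The matrix $g:=1+u$ is unipotent and upper triangular. Set
\[
\Lambda_u:=g\Big(\bigoplus_bx^{\mu_b}K[x]f_b\Big)\supseteq x^wB .
\]
By triangularity, the span $B'$ of the elements $x^if_a$ with $i<\mu_a$ is a complement of $\Lambda_u$ in $B$, and the projection onto $B'$ depends polynomially on $u$. The projection of $x^{\mu_b}f_b$ is $-\sum_ax^{\mu_b}u_{ab}f_a$. So $\Lambda_u$ determines $u$.

The submodule $\Lambda_u$ is stable under $y=xT$ if and only if
\[
(g^{-1}Tg)_{ab}\equiv0\pmod{x^{\mu_a-\mu_b-1}}\qquad\text{for all }(a,b)\in\Pi .
\]
Each pair in $\Pi$ contributes $\mu_a-\mu_b$ unknowns and $\mu_a-\mu_b-1$ polynomial equations, and $u=0$ is a solution. By Krull's theorem, a component $U$ of the solution set has dimension at least $|\Pi|$.

Let $N_u$ be the preimage of $\Lambda_u$ in $P_{\geq0}$. It is admissible, and the terms of negative degree together with those in $B'$ form a basis of $P/N_u$. Finally, $d=\sum_j\binom{D_j+1}2+\sum_a\mu_a$. This gives \eqref{eq:length}, because $s\leq2\sigma$.
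\end{proof}

We will gain $d$ more parameters by keeping the $R$-module and changing the action of $z$. For this we need to know that the $R$-modules $P/N_u$ really vary.

\begin{lemma}\label{lem:iso}
For each $u\in U$, the set of $u'\in U$ such that $P/N_{u'}\cong P/N_u$ as $R$-modules has dimension at most $4k^2wD_1$.
\end{lemma}

\begin{proof}
Write $N:=N_u$ and $N':=N_{u'}$. Lift an isomorphism $P/N\to P/N'$ to $\Phi\in\End_R(P)$, so that $\Phi^{-1}(N')=N$. Since $N'\subseteq\mm P$, the map $\Phi$ is onto modulo $\mm$, and it becomes invertible after localizing at $\mm$. As $P/P_{\geq w}$ is supported at $\mm$, it follows that $N'=\Phi(N)+P_{\geq w}$.

Let $\Phi_\delta$ be the homogeneous part of $\Phi$ of degree $\delta$. The element $x^{D_j+w}e_j$ has degree $w$ and lies in $N$, so its image lies in $P_{\geq0}$. Since $P$ is torsion-free, $\Phi_\delta=0$ for $\delta<-w$. The parts with $\delta\geq w$ send $N$ into $P_{\geq w}$. Hence
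\begin{equation}\label{eq:psi}
N_{u'}=\Psi(N)+P_{\geq w}\quad\text{for some }\Psi\in E:=\bigoplus_{-w\leq\delta<w}\End_R(P)_\delta .
\end{equation}

For these $\delta$, each of the $k^2$ entries of an element of $\End_R(P)_\delta$ is a binary form of degree less than $D_1+w\leq2D_1$. So $\dim E\leq4k^2wD_1$. The pairs $(\Psi,u')$ satisfying \eqref{eq:psi} form a constructible set, which projects injectively to $E$. The bound follows.
\end{proof}

\begin{theorem}\label{th:lower}
For some $d$ satisfying \eqref{eq:length} there is a component $W$ of $H_d$, with at most $k$ layers, such that
\[
\sum_{i\leq j}\lambda_i(W)\geq\frac12\sum_{i\leq j}D_i^2\qquad(1\leq j\leq k)
\]
and
\[
\dim W\geq d+\frac{\sigma^2}2-\frac{\sigma^2}{2w}-4k^2wD_1 .
\]
\end{theorem}

\begin{proof}
Let $X_u,Y_u$ be the matrices of $x,y$ on $P/N_u$. After shrinking $U$, their commutants have constant dimension $e$ and form a vector bundle over $U$. Let $\mathcal C$ be the image of the map
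\[
\GL_d\times U\ni(g,u)\longmapsto(gX_ug^{-1},\,gY_ug^{-1}).
\]
In a fibre of this map, $u$ moves within one isomorphism class of $R$-modules. For fixed $u$, the element $g$ moves in a coset of an automorphism group of dimension $e$. By Lemma \ref{lem:iso},
\[
\dim\mathcal C\geq d^2+\dim U-4k^2wD_1-e .
\]

Let $\mathcal T$ be the set of quadruples $(X,Y,Z,v)$ as in (F1) with $(X,Y)\in\mathcal C$. It is irreducible and constructible, being the image of an open subset of a vector bundle over $\GL_d\times U$. Its fibres over $\mathcal C$ are open in vector spaces of dimension $e+d$. They are non-empty, because each $P/N_u$ is a quotient ring of $S$. So $\dim\mathcal T=\dim\mathcal C+e+d$.

The image of $\mathcal T$ in $H_d$ is therefore irreducible, of dimension at least $d+\dim U-4k^2wD_1$. Let $W$ be a component containing it. Lemma \ref{lem:family} gives the bound on $\dim W$.

Moreover, $W$ contains $\Gamma=\operatorname{Spec}P/N_u$ for $u\in U$. For this scheme, $A_k(\Gamma)=\OO_\Gamma$, and $A_j(\Gamma)$ maps onto $\bigoplus_{i\leq j}R/\mm^{D_i}$. The statements on the layers follow from \eqref{eq:semi}.
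\end{proof}

\section{Elementary components with prescribed layers}\label{sec:main}

The component in Theorem \ref{th:lower} need not be elementary. To pass to its constituents we replace $\|\cdot\|$ by a linear function that dominates it. For a vector $D$ of $k$ positive real numbers with sum $\sigma$, and for $\nu\in\mathbb R^k_{\geq0}$, set
\[
L_D(\nu):=\sigma\sum_{j=1}^k\frac{\nu_j}{D_j}.
\]
This function does not change when $D$ is rescaled. Expanding the squares shows that
\begin{equation}\label{eq:CS}
L_D(\nu)-\|\nu\|=\sigma\sum_{j=1}^k\frac{(\sqrt{\nu_j}-\tau D_j)^2}{D_j},\qquad\text{where }\tau:=\frac1\sigma\sum_j\sqrt{\nu_j}.
\end{equation}

\begin{proposition}\label{prop:key}
Let $k,w,D_1,\dots,D_k$ be as in Section \ref{sec:lower}, and set
\[
\varepsilon:=\frac2{\sum_jD_j^2}\Big(\frac{\sigma^2}{2w}+4k^2wD_1+\frac{3\sigma^2w}{D_k}\Big).
\]
Assume that $\varepsilon<\sigma/D_1-2$. Then there is a non-trivial elementary component $V$, with at most $k$ layers and with $\ell(V)\leq\frac12\sum_jD_j^2+3\sigma w$, such that $\nu:=\lambda(V)/\ell(V)$ satisfies
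\begin{equation}\label{eq:squeeze}
L_D(\nu)-\varepsilon\ \leq\ \frac{\dim V}{\ell(V)}-1\ \leq\ \|\nu\|\ \leq\ L_D(\nu).
\end{equation}
\end{proposition}

\begin{proof}
For a component $V$ with at most $k$ layers, define its \emph{defect} as
\[
\Delta(V):=\ell(V)+L_D(\lambda(V))-\dim V .
\]
Let $W$ and $d$ be as in Theorem \ref{th:lower}, and set $s_j:=\sum_{i\leq j}(\lambda_i(W)-D_i^2/2)$. Then $s_j\geq0$ for all $j\leq k$, and $s_k\leq3\sigma w$ by \eqref{eq:length}. Summation by parts gives
\[
L_D(\lambda(W))-\frac{\sigma^2}2=\frac{\sigma s_k}{D_k}-\sigma\sum_{j<k}s_j\Big(\frac1{D_{j+1}}-\frac1{D_j}\Big)\leq\frac{3\sigma^2w}{D_k}.
\]
With the lower bounds for $\dim W$ and for $d$, this yields $\Delta(W)\leq\varepsilon d$.

By Lemmas \ref{lem:product} and \ref{lem:additive}, the constituents of $W$ have at most $k$ layers, their lengths add up to $d$, and their defects add up to $\Delta(W)$. So some constituent $V$ has $\Delta(V)\leq\varepsilon\,\ell(V)$, which is the first inequality in \eqref{eq:squeeze}.

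The trivial component has defect $\sigma/D_1-2>\varepsilon$, so $V$ is non-trivial. The second inequality is then Theorem \ref{th:upper}, and the third follows from \eqref{eq:CS}.
\end{proof}

\begin{theorem}\label{th:main}
Let $k\geq3$ and let $\alpha_1\geq\dots\geq\alpha_k\geq0$ be real numbers such that
\[
\alpha_1^2+\dots+\alpha_k^2=1,\qquad\alpha_1\leq\alpha_2+\dots+\alpha_k .
\]
Then there is a sequence of elementary components $V_t$ of Hilbert schemes of points of $\A^3$, each with at most $k$ layers, such that $\ell(V_t)\to\infty$ and
\[
\frac{\lambda_j(V_t)}{\ell(V_t)}\longrightarrow\alpha_j^2\quad(1\leq j\leq k),\qquad\frac{\dim V_t}{\ell(V_t)}\longrightarrow1+(\alpha_1+\dots+\alpha_k)^2 .
\]
\end{theorem}

\begin{proof}
Since $k\geq3$, the linear inequalities on $\alpha$ define a convex cone with non-empty interior. By a diagonal argument, we may assume that all of them are strict and that $\alpha_1^2$ is irrational.

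For a large integer $t$, take $D_j:=\lfloor t\alpha_j\rfloor$ and $w:=\lfloor\sqrt t\rfloor$. Then \eqref{eq:gaps} holds and $\varepsilon=O(t^{-1/2})$. The number $\sigma/D_1-2$ tends to $(\alpha_2+\dots+\alpha_k-\alpha_1)/\alpha_1>0$. So Proposition \ref{prop:key} applies and provides $V_t$ and $\nu^{(t)}$.

The vectors $\nu^{(t)}$ lie in the standard simplex, and $L_D\to L_\alpha$. By \eqref{eq:squeeze}, every limit point $\nu$ satisfies $\|\nu\|=L_\alpha(\nu)$. By \eqref{eq:CS}, the vector $(\sqrt{\nu_j})_j$ is then proportional to $\alpha$, hence equal to it. This proves the first limit, and the second follows from \eqref{eq:squeeze}. Finally, $\ell(V_t)\to\infty$ because the fractions $\lambda_1(V_t)/\ell(V_t)$ have an irrational limit.
\end{proof}

\begin{corollary}\label{cor:ratios}
Let $k\geq3$. For the elementary components $V$ with at most $k$ layers, the ratios $\dim V/\ell(V)$ are at most $k+1$, and their closure contains $[3,k+1]$. In particular:
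\begin{itemize}
\item[(i)] every real number $\geq3$ is a limit of ratios $\dim V/\ell(V)$ of elementary components;
\item[(ii)] there are infinitely many elementary components whose general member lies on a surface of multiplicity at most three.
\end{itemize}
\end{corollary}

\begin{proof}
The upper bound follows from Theorem \ref{th:upper}, since $\|\lambda\|\leq k\sum\lambda_j$. The vectors $\alpha$ in Theorem \ref{th:main} form a connected set. On it, $(\sum\alpha_j)^2$ takes the value $2$ at $(1,1,0,\dots,0)/\sqrt2$ and the value $k$ at $(1,\dots,1)/\sqrt k$. For (ii), note that the ideal of a scheme with at most three layers contains a monic cubic polynomial in $z$.
\end{proof}

\begin{remark}
The inequality $\alpha_1\leq\alpha_2+\dots+\alpha_k$ is used only to rule out the trivial constituent. We do not know whether it is necessary.
\end{remark}

\section{Applications}\label{sec:applications}

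\subsection{The number of components of a Hilbert scheme}

We now let $k$ grow and count the shapes that Proposition \ref{prop:key} can distinguish.

\begin{theorem}\label{th:count}
There is an absolute constant $c>0$ such that, for all sufficiently large $m$ and $d$:
\begin{itemize}
\item[(i)] the schemes $H_2,\dots,H_m$ have together at least $\exp(c\,m^{1/9})$ elementary components;
\item[(ii)] $H_d$ has at least $\exp(c\,d/\log^8d)$ components.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $k$ be a large even integer. For each $\beta\in\{0,1\}^k$ with exactly $k/2$ ones, put $h_j:=3k-2j+\beta_j$. Then $3k>h_1>\dots>h_k\geq k$, and $\gamma:=\sum h_j=2k^2-k/2$ does not depend on $\beta$. Set
\[
w:=10^5k^2,\qquad M:=10^{10}k^3,\qquad D_j:=Mh_j .
\]
Condition \eqref{eq:gaps} holds. From $kM\leq D_j\leq3kM$ and $\sigma\leq2k^2M$ we get
\[
\varepsilon\leq\frac{4k}w+\frac{48w}M=\frac{52}{10^5k}.
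\]
On the other hand, $\sigma/D_1\geq\gamma/(3k)\geq k/3$. So Proposition \ref{prop:key} gives a non-trivial elementary component $V_\beta$ of length $O(k^9)$.

Let $\nu:=\lambda(V_\beta)/\ell(V_\beta)$ and $\tau:=\sqrt{\|\nu\|}/\gamma$. By \eqref{eq:squeeze},
\[
\|\nu\|\geq L_D(\nu)-\varepsilon\geq\frac\gamma{3k}-\varepsilon\geq\frac\gamma{4k}.
\]
Since $L_D=L_h$, we can apply \eqref{eq:CS} with $h$ in place of $D$. With \eqref{eq:squeeze} this gives
\[
\sum_j\Big(\frac{\sqrt{\nu_j}}\tau-h_j\Big)^2\leq\frac{3k\varepsilon}{\gamma\tau^2}=\frac{3k\gamma\varepsilon}{\|\nu\|}\leq12k^2\varepsilon<\frac k{100}.
\]
The vector $(\sqrt{\nu_j}/\tau)_j$ depends only on the component $V_\beta$. Hence, if $V_\beta=V_{\beta'}$, then $\beta$ and $\beta'$ differ in at most $k/25$ places.

By the entropy bound, a Hamming ball of radius $k/25$ has at most $2^{k/4}$ elements. There are at least $2^k/(k+1)$ vectors $\beta$. So we obtain at least $2^{k/2}$ distinct components of length $O(k^9)$, which proves (i).

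(ii) By (i), for some $m=O(\log^9d)$ there are at least $d^2$ non-trivial elementary components of length at most $m$. Choose any $r:=\lfloor d/m\rfloor$ of them, and add copies of the trivial component until the total length is $d$. By Lemma \ref{lem:product}, different choices give different components of $H_d$. The number of choices is at least $\binom{d^2}r\geq d^r$. This proves (ii), after decreasing $c$.
\end{proof}

Recall that the Hilbert polynomials of proper non-empty subschemes of $\PP^n$ are exactly the sums
\[
p(t)=\sum_{i=1}^r\binom{t+b_i-i+1}{b_i},\qquad n>b_1\geq\dots\geq b_r\geq0,
\]
and that this expression is unique (see \cite{Gr}). The number $a(p)$ of indices with $b_i=0$ is the \emph{last Gotzmann coefficient} of $p$. For curves of degree $e$ and genus $g$ it equals $\binom{e-1}2-g$.

\begin{corollary}\label{cor:general}
Let $n\geq3$ and let $p$ be as above, with $a:=a(p)$ sufficiently large. Then $\Hilb_{p}(\PP^n)$ has at least $\exp(c\,a/\log^8a)$ components.
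\end{corollary}

\begin{proof}
Consider the subschemes of $\A^n$ of length $a$ on which the projection to $\A^3$ is a closed immersion. They form an open subset of $\Hilb_a(\PP^n)$, which is a vector bundle over $H_a$. So $\Hilb_a(\PP^n)$ has at least as many components as $H_a$. This settles the case $p=a$.

Otherwise, $q:=p-a$ is a Hilbert polynomial with $a(q)=0$. By uniqueness of the expression above, $q-j$ is not a Hilbert polynomial for any $j>0$. Hence a scheme with Hilbert polynomial $q$ has no isolated points.

Fix a component $Y$ of $\Hilb_q(\PP^n)$. For each component $W$ of $\Hilb_a(\PP^n)$, the disjoint unions of a member of $Y$ and a member of $W$ are dense in a component of $\Hilb_p(\PP^n)$, because the union map is \'etale. The part of a general such union that is supported at isolated points is a general member of $W$. So different $W$ give different components.
\end{proof}

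The lower bounds of \cite[\S6.1]{BCR} are obtained by counting certain Borel-fixed points. The next corollary shows that counts of this kind miss most components, already in $\PP^3$.

\begin{corollary}\label{cor:borel}
There is $c'>0$ with the following property. For every term order and all large $d$, some Borel-fixed ideal is the double-generic initial ideal of at least $\exp(c'd/\log^8d)$ components of $\Hilb_d(\PP^3)$.
\end{corollary}

\begin{proof}
A Borel-fixed point of $\Hilb_d(\PP^3)$ is supported at the Borel-fixed point of $\PP^3$, where it is given by a monomial ideal of colength $d$ in three variables. There are $\exp(O(d^{2/3}))$ such ideals \cite{Wr}. Now apply Theorem \ref{th:count} and the pigeonhole principle.
\end{proof}

\subsection{Minimal Hilbert functions on a component}\label{sub:conj}

Here $K$ has characteristic zero. Let $Y$ be a closed irreducible subset of a Hilbert scheme of $\PP^n$ that is stable under linear changes of coordinates. It is conjectured in \cite[\S6.2]{BCR} that the deglex double-generic initial ideal $\mathbf G_Y$ defines a scheme whose Hilbert function is the minimum on $Y$. The additivity argument of Lemma \ref{lem:additive} leads to a counterexample.

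\begin{proposition}\label{prop:conj}
There is a component $Y$ of $\Hilb_{16}(\PP^4)$ such that the scheme defined by $\mathbf G_Y$ has Hilbert function $10$ in degree $2$, while another member of $Y$ has Hilbert function at most $9$ in degree $2$.
\end{proposition}

\begin{proof}
The subschemes of $\A^4$ supported at one point and with local Hilbert function $(1,4,3)$ form an elementary component $V$ \cite{CEVV}. Let $Y$ be the closure of the component with constituents $V,V$. We use affine coordinates $x_1\prec\dots\prec x_4$. As in Remark \ref{rem:gin}, $\mathbf G_Y$ is generated by the lexicographic initial ideal of a general member.

The coordinate ring of a general member of $V$ supported at the origin has the basis $1,x_1,x_1^2,x_2,x_1x_2,x_2^2,x_3,x_4$. Adjoin the generators $1,x_2,x_2^2,x_3,x_4$ one at a time. The resulting $K[x_1]$-submodules have dimensions $3,5,6,7,8$. The third is the image of $K[x_1,x_2]$, and the fourth is the image of $K[x_1,x_2,x_3]$. These statements are invariant under translation.

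For a union of two such schemes whose supports have different $x_1$-coordinates, the dimensions double. So the terms outside the lexicographic initial ideal are
\[
x_1^i\ \ (i\leq5),\qquad x_2x_1^i\ \ (i\leq3),\qquad x_2^2x_1^i,\ x_3x_1^i,\ x_4x_1^i\ \ (i\leq1).
\]
Exactly ten of them have degree at most $2$.

Now the ideal $(x_2,x_3,x_4)^2+(x_1x_4)+(x_1,\dots,x_4)^3$ defines a member of $V$. Its union with a translate along the $x_1$-axis belongs to $Y$, and it lies on the six quadrics that generate $(x_2,x_3,x_4)^2$. So its Hilbert function in degree $2$ is at most $15-6=9$.
\end{proof}

\end{document}
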